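\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\SJ}{\mathcal{J}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Ztop}{Z^{\mathrm{top}}}
\newcommand{\ZHod}{Z^{\mathrm{Hod}}}
\newcommand{\Cont}{\mathrm{Cont}}
\DeclareMathOperator{\msupp}{SS}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\sc Example}

\title{Jet schemes and Verdier specializations}
\author{Claude}
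\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the direct images of all the jet schemes of a complex
analytic subspace have their micro-supports in a single Lagrangian set,
which is read off from its Verdier specialization. The singularities
are arbitrary and no Thom condition is assumed. We deduce a formula for
topological zeta functions in terms of Euler obstructions, and show that
the Hodge and topological zeta functions of any hypersurface are constant
along its Whitney strata. The method also gives a short proof, without
Floer theory, that $\mu$-constant families are equimultiple.
\end{abstract}

\section{Introduction}

This paper has two goals. The first is to show that the Verdier
specialization of a subvariety controls all of its jet schemes and not only
its Milnor fibers. The second is to express the zeta functions built from
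these jet schemes in terms of Euler obstructions.
Fernandes and Takeuchi \cite{FT26} recently described the stalks and
characteristic cycles of the Verdier specializations of complete
intersections under a Thom condition, as a basis for the sheaf theoretical
study of non-isolated singularities. Finer invariants, such as the
multiplicity, the contact loci and the zeta functions of Denef and Loeser
\cite{DL92}, \cite{DL01}, have stayed outside such a microlocal theory.
They are computed on a resolution, and topology does not determine them.
For the topological zeta function this was shown in \cite{ACLM02}, and for
the multiplicity it is the subject of the recent preprint \cite{Ope26}.
Thom's isotopy lemmas therefore say nothing about their variation.
Hironaka \cite{Hir69} proved that the multiplicity is constant along Whitney
strata. Its constancy in $\mu$-constant families of isolated hypersurface
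singularities remained open for about fifty years, until Fern\'andez de
Bobadilla and Pe{\l}ka \cite{FP24} proved it by Floer theory, building on
McLean \cite{McL19}. In view of the conjectures of \cite{BFLN22}, they
suggested studying the variation of contact loci instead, and remarked that
this did not seem easy. We carry out this study with no restriction on the
codimension or on the singular locus.

\medskip
To state the results we fix some notation. Let $X$ be a complex manifold of
dimension $n$ and $Y\subset X$ a nowhere dense closed complex subspace,
possibly non-reduced. Locally it is defined by a map
$f=(f_1,\ldots,f_d)\colon X\to\CC^d$, with graph embedding $i_f$. As in
\cite{FT26}, consider the Verdier specialization \cite{Ver83}
\begin{equation}
\mathcal{G}\coloneqq
\mathrm{Sp}_{X\times\{0\}|X\times\CC^d}({i_f}_\ast\CC_X[n]),
\end{equation}
a perverse sheaf on $X\times\CC^d$, and set
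\begin{equation}
\Lambda_Y\coloneqq\{(x;\xi)\in T^\ast X\mid
(x,0;\xi,0)\in\msupp(\mathcal{G})\}.
\end{equation}
This set depends only on $Y$ (Lemma \ref{lem-lambda}). We also use the
relative conormal space
\begin{equation}
T_f^\ast X\coloneqq
\overline{\{(x;\eta\cdot df(x))\mid x\in X,\ \eta\in\CC^d\}}
\quad\subset T^\ast X,
\end{equation}
where $\eta\cdot df=\sum_i\eta_i\,df_i$.
Let $\pi\colon J_mX\to X$ be the bundle of $m$-jets of curves in $X$. The
map $f$ induces
\begin{equation}
j_mf\colon J_mX\longrightarrow A_m\coloneqq(\CC[z]/z^{m+1})^d,
\end{equation}
whose zero set is the jet scheme $J_mY$. For a field $\kk$ and a Zariski
locally closed subset $W\subset A_m$ we put
\begin{equation}
\SJ_m(Y)\coloneqq R\pi_!\kk_{J_mY},\qquad
\SC_W(f)\coloneqq R\pi_!\kk_{(j_mf)^{-1}(W)}.
\end{equation}
The stalk of $\SJ_m(Y)$ at $x$ is the compactly supported cohomology of the
space of $m$-jets of $Y$ centered at $x$. For $d=1$ and $W=\{z^m\}$, the
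stalks of $\SC_W(f)$ are the cohomology groups of the contact loci of
\cite{BFLN22}. Our main result is the following.

\begin{theorem}\label{thm-main}
For every $m\geq0$ and every $W\subset A_m$ as above, we have
\begin{equation}
\msupp(\SJ_m(Y))\subset\Lambda_Y,\qquad
\msupp(\SC_W(f))\subset T_f^\ast X.
\end{equation}
\end{theorem}

The right hand sides do not depend on $m$. If $Y$ is a hypersurface, then
$\Lambda_Y=\msupp(\CC_Y)$, so the first bound is attained for $m=0$ and
$\kk=\CC$. Thus the jet schemes of a hypersurface have no characteristic
codirections other than those of the hypersurface itself. The same sets
govern restriction to submanifolds.

\begin{theorem}\label{thm-restr}
Let $H\subset X$ be a submanifold of codimension $c$ and $x\in H\cap Y$. If
$(T_H^\ast X)_x\cap\Lambda_Y=\{0\}$, then near $x$ we have
\begin{equation}
\SJ_m(Y)|_H\simeq\SJ_m(Y\cap H)[-2mc].
\end{equation}
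If $(T_H^\ast X)_x\cap T_f^\ast X=\{0\}$, then near $x$ we have
$\SC_W(f)|_H\simeq\SC_W(f|_H)[-2mc]$.
\end{theorem}

When $X$ and $Y$ are algebraic, let $\ZHod_{Y,x}(T)$ and $\Ztop_{Y,x}(s)$
be the local Hodge and topological zeta functions at $x$ (see Section
\ref{sec-pre}). Let $S_1,\ldots,S_r$ be the irreducible closed subvarieties
of $X$ whose conormal varieties are contained in $\Lambda_Y$.

\begin{theorem}\label{thm-zeta}
In the algebraic situation the following hold.
\begin{enumerate}
\item[\rm(i)] Let $\mathcal{S}$ be an algebraic Whitney stratification of
$Y$ with connected strata such that
$\Lambda_Y\subset\bigsqcup_{S\in\mathcal{S}}T_S^\ast X$. Then $\ZHod_{Y,x}$
and $\Ztop_{Y,x}$ are constant on each stratum.
\item[\rm(ii)] If $H\ni x$ is a smooth subvariety with
$(T_H^\ast X)_x\cap\Lambda_Y=\{0\}$, then the pairs $(X,Y)$ and
$(H,Y\cap H)$ have the same Hodge and topological zeta functions at $x$.
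\item[\rm(iii)] There are rational functions $c_\alpha(s)\in\QQ(s)$ such that
\begin{equation}
\Ztop_{Y,x}(s)=1+\sum_{\alpha=1}^r c_\alpha(s)\cdot\Eu_{S_\alpha}(x)
\qquad(x\in X).
\end{equation}
\end{enumerate}
\end{theorem}

By (iii), every pole of $\Ztop_{Y,x}$ already occurs at a general point of
some $S_\alpha$ through $x$ (Corollary \ref{cor-poles}). For hypersurfaces
the condition in (i) is automatic, and we obtain the following extension of
Hironaka's theorem.

\begin{corollary}\label{cor-whitney}
Let $Y=\{f=0\}$ be a hypersurface with arbitrary singularities. Along a
connected stratum of any Whitney stratification of $Y$, the compactly
supported cohomology groups of the spaces of $m$-jets and of the contact
loci centered at a point form local systems, for all $m$. In the algebraic
situation, $\ZHod_{Y,x}$ and $\Ztop_{Y,x}$ are constant along the stratum.
\end{corollary}

The equimultiplicity theorem of \cite{FP24} also follows in a few lines
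(Corollary \ref{cor-mu}).

\medskip
The idea of the proofs is simple. If $\xi\notin T_f^\ast X$, there are
bounded vectors $w$ tangent to the fibers of $f$ with $\xi(w)=1$. We perturb
a holomorphic disc $u$ on a tiny annulus around its center so that
$\partial u/\partial\bar z$ is a multiple of $w$. Then $f\circ u$ stays
holomorphic and hardly changes, whereas the center of the disc moves by a
definite amount. The perturbed disc need not be unique, but it exists with
degree one, and this suffices in cohomology. We use the classical fixed
point method for nonlinear Cauchy--Riemann equations and Dold's transfer
\cite{Dol76}. The construction can be viewed as a finite dimensional
substitute for the continuation maps of Floer theory. The passage from an
ideal to the function $\sum_i\eta_if_i$ is a familiar device, used for
instance in \cite{Mus22}.

\medskip
We close with the limits of these results. In codimension $\geq2$ the
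Whitney conditions alone do not suffice (Example \ref{ex-ci}), so the
Verdier specialization cannot be replaced by the constant sheaf on $Y$.
Corollary \ref{cor-poles} reduces the monodromy conjecture for topological
zeta functions to finitely many types of points, but does not prove it. We
also do not settle Zariski's multiplicity question for all topologically
trivial families with non-isolated singularities.

\section{Preliminary notions and known results}\label{sec-pre}

We use the language of \cite{KS90} and identify $T^\ast X$ with the real
cotangent bundle by $\xi\mapsto\operatorname{Re}\xi$. A point of $T^\ast X$
lies outside $\msupp(F)$ if it has a neighborhood $U$ such that
\begin{equation}\label{eq-ss}
(R\Gamma_{\{\varphi\geq0\}}F)_y=0
\end{equation}
for every real $C^1$ function $\varphi$ and every point $y$ with
$\varphi(y)=0$ and $d\varphi(y)\in U$. In a distinguished triangle, the
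micro-support of each term is contained in the union of the other two. If
$\msupp(F)$ lies in the zero section, the cohomology sheaves of $F$ are
locally constant. For complex constructible $F$, the set $\msupp(F)$ is
$\CC^\ast$-conic and invariant under Verdier duality, and
$(\phi_\ell F)_x=0$ for every holomorphic function $\ell$ with $\ell(x)=0$
and $d\ell(x)\notin\msupp(F)$ (see \cite[Chapters V and VIII]{KS90}).
Complex Whitney stratifications are $\mu$-stratifications by \cite{Tei82}
and \cite{Tro89}. Hence \cite[Proposition 8.4.1]{KS90} gives the following.

\begin{lemma}\label{lem-adapt}
Let $\mathcal{S}$ be a complex Whitney stratification of $X$. If
$\msupp(F)\subset\bigsqcup_{S\in\mathcal{S}}T_S^\ast X$, then the cohomology
sheaves of $F$ are locally constant on each stratum.
\end{lemma}

We need two facts on conormal spaces.

\begin{theorem}[\cite{Gin86}, \cite{BMM94}, \cite{FKT26}]\label{thm-limit}
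Let $N$ be a complex manifold, $M\subset N\times\CC$ a closed analytic
subset and $t\colon N\times\CC\to\CC$ the projection. Assume that
$M\setminus t^{-1}(0)$ is a connected manifold on which $t$ is a
submersion, with fibers $M_\tau$. Then $\msupp(\psi_t\CC_M)$ is the set of
limits of points of $T_{M_\tau}^\ast N$ as $\tau\to0$, $\tau\neq0$.
\end{theorem}

\begin{theorem}[\cite{SKKO80}, \cite{Gin86}, \cite{BMM94}]\label{thm-hyp}
For a hypersurface $Y=\{f=0\}$ we have $T_f^\ast X|_Y=\msupp(\CC_Y)$. This
set is contained in $\bigsqcup_{S\in\mathcal{S}}T_S^\ast X$ for every Whitney
stratification $\mathcal{S}$ of $Y$.
\end{theorem}

In a coordinate chart we identify an $m$-jet with a polynomial map
$\gamma\colon\CC\to\CC^n$ of degree $\leq m$. Then $\pi(\gamma)=\gamma(0)$,
and $j_mf(\gamma)$ is the Taylor polynomial of $f\circ\gamma$. It depends
polynomially on the non-constant coefficients of $\gamma$. Compactifying the
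fibers of $\pi$ by projective spaces, we see from
\cite[Proposition 8.5.7]{KS90} that $\SJ_m(Y)$ and $\SC_W(f)$ are complex
constructible.

Now let $X$ and $Y$ be algebraic. Let $\Cont_m\subset J_mX$ be the set of
jets along which the ideal of $Y$ has order exactly $m$. In the Grothendieck
ring of $X$-varieties localized at $\LL$ we have
\begin{equation}\label{eq-cont}
[\Cont_0]=[X]-[Y],\qquad
[\Cont_m]=\LL^n[J_{m-1}Y]-[J_mY]\quad(m\geq1).
\end{equation}
Let $h\colon\widetilde X\to X$ be a log resolution of $Y$ which is an
isomorphism outside $Y$. Write $h^{-1}(Y)=\sum_iN_iE_i$ and
$K_{\widetilde X/X}=\sum_i(\nu_i-1)E_i$, and let $E_I^\circ$ be the set of
points lying exactly on the $E_i$ with $i\in I$. The formula of Denef and
Loeser (\cite{DL01}; for ideals see \cite{VZ08} and
\cite[Chapter 7]{CNS18}) is the following identity over the same ring:
\begin{equation}\label{eq-DL}
\sum_{m\geq0}[\Cont_m]\,\LL^{-nm}T^m
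=\sum_I[E_I^\circ]\prod_{i\in I}
\frac{(\LL-1)\LL^{-\nu_i}T^{N_i}}{1-\LL^{-\nu_i}T^{N_i}}.
\end{equation}
Denoting by $E(\,\cdot\,)$ the Hodge--Deligne polynomial in $u,v$, one sets
\begin{align}
\ZHod_{Y,x}(T)&\coloneqq\sum_{m\geq0}E(\Cont_m\cap\pi^{-1}(x))\,(uv)^{-nm}T^m,\\
\Ztop_{Y,x}(s)&\coloneqq\sum_I\chi(E_I^\circ\cap h^{-1}(x))
\prod_{i\in I}\frac{1}{\nu_i+N_is}.
\end{align}
By \eqref{eq-DL}, for positive integers $s$ the second is the limit of the
first when $u=v=q^{1/2}$, $T=q^{-s}$ and $q\to1$.

For $\kk=\QQ$, the functors $Rg_!$, $g^{-1}$ and $\phi_\ell$ and the Gysin
morphisms lift to mixed Hodge modules \cite{Sai90}. If a complex of mixed
Hodge modules on a smooth connected variety has locally constant cohomology
sheaves, these are variations of mixed Hodge structure. In particular the
Hodge--Deligne polynomial of its stalks is constant.

Finally, the Euler obstructions $\Eu_S$ of the irreducible closed
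subvarieties $S\subset X$ form a basis of the constructible functions
\cite{Mac74}. The number $\chi((\phi_\ell F)_x)$ depends only on the function
$\chi(F)$. It therefore defines a linear form $\phi_{\ell,x}$ on
constructible functions, which we extend to functions with values in
$\QQ(s)$.

\begin{theorem}[\cite{Kas85}, \cite{Gin86}]\label{thm-index}
Let $\varphi=\sum_Sc_S\Eu_S$. Let $x$ be a smooth point of $S$ and $\ell$ a
holomorphic function with $\ell(x)=0$ such that $\ell|_S$ has a
non-degenerate critical point at $x$. Assume that $d\ell(x)$ does not lie in
the conormal variety of any $S'\neq S$ with $c_{S'}\neq0$. Then
$\phi_{\ell,x}(\varphi)=\pm c_S$.
\end{theorem}

\section{Some auxiliary results for holomorphic discs}\label{sec-disc}

In this section we show how to move the center of a jet $\gamma$ while
keeping $j_mf(\gamma)$ almost fixed. Fix a smooth radial function
$\beta_1\geq0$ on $\CC$, supported in $\{1<|\zeta|<2\}$, with
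$\frac1\pi\int\beta_1\,dA=1$, where $dA$ is Lebesgue measure. Set
$c_0\coloneqq8\sup\beta_1$. For $\rho>0$ put
$\beta(\zeta)\coloneqq\rho^{-2}\beta_1(\zeta/\rho)$ and
$D_\rho\coloneqq\{\rho\leq|\zeta|\leq2\rho\}$. For a smooth map
$h\colon\CC\to\CC^n$ let $\|h\|\coloneqq\sup_{D_\rho}|h|$ and
\begin{equation}
\mathsf{T}h(z)\coloneqq\frac1\pi\int
\frac{\beta(\zeta)\,\zeta\,h(\zeta)}{\zeta-z}\,dA(\zeta).
\end{equation}

\begin{lemma}\label{lem-cauchy}
The map $\mathsf{T}h$ is smooth and has the following properties.
\begin{enumerate}
\item[\rm(i)] $\partial(\mathsf{T}h)/\partial\bar z=-\beta(z)zh(z)$. In
particular, $\mathsf{T}h$ is holomorphic on $\{|z|<\rho\}$.
\item[\rm(ii)] $\mathsf{T}h(0)=\frac1\pi\int\beta h\,dA$. If $h$ agrees on
$D_\rho$ with a polynomial $b$ in $\zeta$, then $\mathsf{T}h=b$ on
$\{|z|<\rho\}$.
\item[\rm(iii)] $|\mathsf{T}h|\leq c_0\|h\|$ on $\CC$, and
$|\mathsf{T}h(z)|\leq4\rho\|h\|/|z|$ for $|z|\geq4\rho$.
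\item[\rm(iv)] For fixed $\rho$ and $M$, the maps $\mathsf{T}h$ with
$\|h\|\leq M$ are uniformly equicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Smoothness and (i) hold because $1/(\pi z)$ is a fundamental solution of
$\partial/\partial\bar z$. For (ii), expand
$\zeta/(\zeta-z)=\sum_{k\geq0}z^k\zeta^{-k}$ and note that
$\frac1\pi\int\beta\,\zeta^{j-k}dA=\delta_{jk}$. The first bound in (iii)
follows from $\int_{|\zeta|\leq2\rho}|\zeta-z|^{-1}dA\leq4\pi\rho$, and the
second from $|\zeta-z|\geq|z|/2$. Property (iv) follows from the continuity
of translations in $L^1_{\mathrm{loc}}$, applied to the kernel $1/\zeta$.
\end{proof}

\begin{definition}
Let $P$ be a compact metric space. A \emph{fixed point space} over $P$ is
the projection $q\colon\Sigma\to P$ of a set of the form
\begin{equation}
\Sigma=\{(p,v)\in P\times L\mid G(p,v)=v\},
\end{equation}
where $L$ is a non-empty compact convex subset of a Euclidean space and
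$G\colon P\times L\to L$ is continuous.
\end{definition}

In the rest of this section we use Alexander--Spanier cohomology with
coefficients in $\kk$. It agrees with singular cohomology for pairs of
manifolds and for polyhedral pairs, and it satisfies strong excision for
compact pairs \cite[Chapter 6]{Spa66}. The next lemma is a special case of
the results of \cite{Dol76}. A proof is given in Appendix \ref{ap-A}.

\begin{lemma}\label{lem-dold}
For a fixed point space $q\colon\Sigma\to P$ and a closed subset
$Q\subset P$, the map $q^\ast\colon H^\ast(P,Q)\to H^\ast(\Sigma,q^{-1}Q)$ is
injective.
\end{lemma}

The following proposition is the heart of the paper. We give $A_m$ the
maximum of the norms of the coefficients, and write $\CC[z]_{\leq m}$ for
the polynomials of degree $\leq m$.

\begin{proposition}\label{prop-move}
Let $B\subset\CC^n$ be the closed ball of radius $3r$ centered at $0$, let
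$f$ be a holomorphic map from a neighborhood of $B$ to $\CC^d$, and let $t$
be a linear form on $\CC^n$. Assume that for some $C>0$ the convex set
\begin{equation}
K\coloneqq\{w\in\CC^n\mid t(w)=1,\ |w|\leq C\}
\end{equation}
meets $\ker df(x)$ for every $x\in B$. Set $\tau\coloneqq r/(2c_0C)$. Let
$P$ be a compact metric space, and let $\gamma_p\in J_m\CC^n$ and
$b_p\in\CC[z]_{\leq m}$ depend continuously on $p\in P$, with
$|\gamma_p(0)|<r$ and $|b_p(0)|\leq\tau$.

Then for any $\e>0$ there exist a fixed point space $q\colon\Sigma\to P$ and
a continuous map $\gamma'\colon\Sigma\to J_m\CC^n$, with centers in $B$, such
that at each point of $\Sigma$ over $p$ we have
\begin{enumerate}
\item[\rm(a)] $t\circ\gamma'=t\circ\gamma_p+b_p$;
\item[\rm(b)] $\gamma'(0)$ is at distance $<\e$ from $\gamma_p(0)+b_p(0)K$;
\item[\rm(c)] $\gamma'=\gamma_p$ if $b_p=0$;
\item[\rm(d)] $|j_mf(\gamma')-j_mf(\gamma_p)|<\e$.
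\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_f\coloneqq\sup_B\|df\|$. We make four choices, in the following
order.

First choose $R>0$ such that $|\gamma_p(z)|\leq2r$ for all $p\in P$ and
$|z|\leq R$.

Second, choose $0<\rho\leq R/4$ so small that for all $p\in P$ and
$0\leq k\leq m$ we have
\begin{equation}\label{eq-rho}
\|b_p\|\leq2\tau,\qquad C\|b_p-b_p(0)\|<\e,\qquad
8M_fC\tau\rho R^{-k-1}<\e/2.
\end{equation}
If $\|h\|\leq2C\tau$, then $|\mathsf{T}h|\leq r$ by Lemma
\ref{lem-cauchy}(iii). Hence $u=\gamma_p+\mathsf{T}h$ maps the disc
$\{|z|\leq R\}$ into $B$. We call such maps $u$ admissible.

Third, choose $\delta>0$ with $4\tau\delta\rho^{-k}<\e/2$ for
$0\leq k\leq m$. There is a continuous map $w\colon B\to K$ with
\begin{equation}\label{eq-w}
|df(x)w(x)|<\delta\qquad(x\in B).
\end{equation}
Indeed, near each point of $B$ a constant vector in $K$ satisfies this
inequality. The condition is convex, so these vectors can be glued by a
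partition of unity.

Fourth, choose smooth functions $\chi_1,\ldots,\chi_N\geq0$ whose sum is $1$
on $D_\rho$, and points $\zeta_j\in D_\rho$, such that
\begin{equation}\label{eq-osc}
\|df(u(\zeta))-df(u(\zeta_j))\|\leq\delta/C
\qquad(\zeta\in D_\rho\cap\operatorname{supp}\chi_j)
\end{equation}
for every admissible $u$. By Lemma \ref{lem-cauchy}(iv), this holds as soon
as the supports are small enough and $\zeta_j\in\operatorname{supp}\chi_j$.

For $p\in P$ and $v=(v_1,\ldots,v_N)\in K^N$ we now set
\begin{equation}
h_{p,v}\coloneqq b_p\sum_{j=1}^N\chi_jv_j,\qquad
u_{p,v}\coloneqq\gamma_p+\mathsf{T}h_{p,v}.
\end{equation}
The map $u_{p,v}$ is admissible. We thus obtain a continuous map
\begin{equation}
G\colon P\times K^N\longrightarrow K^N,\qquad
G(p,v)\coloneqq\bigl(w(u_{p,v}(\zeta_j))\bigr)_{1\leq j\leq N}.
\end{equation}
Let $\Sigma$ be its fixed point space, and let $\gamma'(p,v)$ be the $m$-jet
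at $0$ of $u_{p,v}$, which is holomorphic on $\{|z|<\rho\}$. It depends
continuously on $(p,v)$.

Since $t\circ h_{p,v}=b_p$ on $D_\rho$, Lemma \ref{lem-cauchy}(ii) gives (a).
The average $\frac1\pi\int\beta\sum_j\chi_jv_j\,dA$ lies in $K$ by convexity.
Hence the same lemma and \eqref{eq-rho} give (b). Property (c) is clear.

To prove (d), let $(p,v)\in\Sigma$ and write $h=h_{p,v}$ and $u=u_{p,v}$.
Since $v_j=w(u(\zeta_j))$, the inequalities \eqref{eq-w} and \eqref{eq-osc}
give $|df(u(\zeta))v_j|\leq2\delta$ on
$D_\rho\cap\operatorname{supp}\chi_j$. Therefore
\begin{equation}\label{eq-small}
|df(u(\zeta))h(\zeta)|\leq4\tau\delta\qquad(\zeta\in D_\rho).
\end{equation}
We have $\partial(f\circ u)/\partial\bar z=-\beta z\,df(u)h$. By the
Cauchy--Pompeiu formula, the $k$-th Taylor coefficient of
$f\circ u-f\circ\gamma_p$ at $0$ equals
\begin{equation}
\frac1{2\pi i}\int_{|\zeta|=R}
\frac{f(u(\zeta))-f(\gamma_p(\zeta))}{\zeta^{k+1}}\,d\zeta
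+\frac1\pi\int\frac{\beta(\zeta)\,df(u(\zeta))h(\zeta)}{\zeta^k}\,dA.
\end{equation}
On the circle $|\zeta|=R$ we have $|u-\gamma_p|\leq8C\tau\rho/R$ by Lemma
\ref{lem-cauchy}(iii). So the first term has norm $<\e/2$ by \eqref{eq-rho}.
By \eqref{eq-small}, the second has norm at most
$4\tau\delta\rho^{-k}<\e/2$. This proves (d).
\end{proof}

Note that the higher coefficients of $\gamma'$ can be as large as
$\rho^{-m}$. This does no harm, because the fibers of $\pi$ are whole affine
spaces. The next lemma allows us to use fixed point spaces in place of
homotopies. We write $I=[0,1]$.

\begin{lemma}\label{lem-homotopy}
Let $\gamma\colon(P,Q)\to(M,M')$ be a continuous map from a compact
polyhedral pair. Suppose that there are a fixed point space
$q\colon\Sigma\to P\times I$ and a continuous map $\gamma'\colon\Sigma\to M$
such that
\begin{enumerate}
\item[\rm(i)] $\gamma'=\gamma\circ q$ over $P\times\{0\}$;
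\item[\rm(ii)] $\gamma'$ takes values in $M'$ over
$B_1\coloneqq(Q\times I)\cup(P\times\{1\})$.
\end{enumerate}
Then $\gamma^\ast\colon H^\ast(M,M')\to H^\ast(P,Q)$ is zero.
\end{lemma}

\begin{proof}
Set $B_2\coloneqq B_1\cup(P\times\{0\})$ and $\Sigma_i\coloneqq q^{-1}(B_i)$.
By excision we have $H^k(B_2,B_1)\simeq H^k(P,Q)$. Similarly,
$H^k(\Sigma_2,\Sigma_1)$ is the cohomology of the preimage of
$(P\times\{0\},Q\times\{0\})$. Let $c\in H^k(M,M')$. By (i) and (ii), the
class $\gamma'^\ast c\in H^k(\Sigma,\Sigma_1)$ restricts to
$q^\ast\gamma^\ast c\in H^k(\Sigma_2,\Sigma_1)$. Hence the coboundary
$\partial$ of the triple $(\Sigma,\Sigma_2,\Sigma_1)$ kills the latter class,
and
\begin{equation}
q^\ast(\partial\gamma^\ast c)=0\quad\text{in }H^{k+1}(\Sigma,\Sigma_2).
\end{equation}
Lemma \ref{lem-dold} gives $\partial\gamma^\ast c=0$ in
$H^{k+1}(P\times I,B_2)$. Since $H^\ast(P\times I,B_1)=0$, the coboundary of
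the triple $(P\times I,B_2,B_1)$ is bijective. Thus $\gamma^\ast c=0$.
\end{proof}

Every singular homology class of a pair is carried by a map from a compact
polyhedral pair. As $\kk$ is a field, a singular cohomology class is
therefore zero if its pull-backs by all such maps are zero.

\section{Verdier specializations and jet schemes}\label{sec-verdier}

In this section we prove Theorems \ref{thm-main} and \ref{thm-restr}. We
begin with a concrete description of $\Lambda_Y$.

\begin{lemma}\label{lem-lambda}
A point $(x;\xi)$ belongs to $\Lambda_Y$ if and only if $x\in Y$ and there
are sequences $x_j\to x$ and $\eta_j\in\CC^d$ such that
\begin{equation}\label{eq-lambda}
\eta_j\cdot df(x_j)\longrightarrow\xi,\qquad
|\eta_j|\,|f(x_j)|\longrightarrow0.
\end{equation}
The set $\Lambda_Y$ is a closed $\CC^\ast$-conic isotropic analytic subset of
$T_f^\ast X|_Y$, and it is independent of the generators $f_i$.
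\end{lemma}

\begin{proof}
The problem is local on $X$. By definition $\mathcal{G}=\psi_t(\CC_M)[n]$,
where $M=\{(x,y,t)\mid ty=f(x)\}$. For $\tau\neq0$ the conormal bundle of
$M_\tau$ consists of the points
$(x,f(x)/\tau;\eta\cdot df(x),-\tau\eta)$. By Theorem \ref{thm-limit}, we have
$(x;\xi)\in\Lambda_Y$ if and only if there are $x_j\to x$, $\eta_j$ and
nonzero $\tau_j\to0$ with
\begin{equation}\label{eq-seq}
\eta_j\cdot df(x_j)\to\xi,\qquad f(x_j)/\tau_j\to0,\qquad\tau_j\eta_j\to0.
\end{equation}
This implies $x\in Y$ and \eqref{eq-lambda}. Conversely, suppose that these
two conditions hold. Put $a_j=|f(x_j)|$ and $e_j=1+|\eta_j|$, so that
$a_je_j\to0$. Then \eqref{eq-seq} holds with $\tau_j=\sqrt{a_j/e_j}$ if
$a_j\neq0$, and $\tau_j=1/(je_j)$ otherwise.

The set $\Lambda_Y$ is the intersection of the conic Lagrangian analytic set
$\msupp(\mathcal{G})$ with $T^\ast X\times\{0\}$, so it is conic, analytic
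and isotropic. If $f'=Af$ is another system of generators, then $|f|$ and
$|f'|$ are locally comparable, and
$\eta\cdot df'=(\eta A)\cdot df+O(|\eta||f|)$. Hence \eqref{eq-lambda} does
not depend on the generators.
\end{proof}

In particular, $Y$ always has a Whitney stratification $\mathcal{S}$ with
$\Lambda_Y\subset\bigsqcup_{S\in\mathcal{S}}T_S^\ast X$. If $Y$ is algebraic,
then so is $\Lambda_Y$, and $\mathcal{S}$ can be chosen algebraic.

To treat the two halves of our theorems together, we let $(O,\Lambda)$ denote
either of the following pairs:
\begin{enumerate}
\item[(I)] $O=(j_mf)^{-1}(W)$ for a Zariski open subset $W\subset A_m$, and
$\Lambda=T_f^\ast X$;
\item[(II)] $O=J_mX\setminus J_mY$, and $\Lambda=\Lambda_Y\cup T_X^\ast X$.
\end{enumerate}
In both cases $O$ is open in $J_mX$. For $\Omega\subset X$ we set
$O_\Omega\coloneqq O\cap\pi^{-1}(\Omega)$.

\begin{proposition}\label{prop-moveO}
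Let $(x_0;\xi_0)\notin\Lambda$. Take coordinates centered at $x_0$, and let
$t$ be the linear form with $dt=\xi_0$. Then there are $r,C,\tau>0$ with the
following property. For $P$, $\gamma_p$, $b_p$ and $\e$ as in Proposition
\ref{prop-move}, with $\gamma_p\in O$ for all $p$, there exist a fixed point
space $\Sigma$ over $P$ and a continuous map $\gamma'\colon\Sigma\to O$
satisfying {\rm(a)}, {\rm(b)} and {\rm(c)}.
\end{proposition}

\begin{proof}
Consider first case (I). Since $T_f^\ast X$ is closed, there are $r,C>0$ such
that $|t-\eta\cdot df(x)|\geq1/C$ for all $|x|\leq3r$ and $\eta\in\CC^d$. The
distance from $t$ to the span of the $df_i(x)$ is the norm of the
restriction of $t$ to $\ker df(x)$. Hence $K$ meets $\ker df(x)$, and
Proposition \ref{prop-move} applies. The set of all $j_mf(\gamma_p)$ is a
compact subset of the open set $W$. After decreasing $\e$, property (d)
therefore gives $\gamma'\in O$.

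In case (II) we use the function $g(x,\eta)\coloneqq\eta\cdot f(x)$ on
$X\times\CC^d$. We claim that
\begin{equation}
(x_0,0;\xi_0,0)\notin T_g^\ast(X\times\CC^d).
\end{equation}
Otherwise there are $(x_j,\eta_j)\to(x_0,0)$ and $\lambda_j\in\CC$ with
$\lambda_j\eta_j\cdot df(x_j)\to\xi_0$ and $\lambda_jf(x_j)\to0$. As
$\xi_0\neq0$, we have $|\lambda_j|\to\infty$, and so $x_0\in Y$. Moreover
$|\lambda_j\eta_j||f(x_j)|\to0$. This means that $(x_0;\xi_0)\in\Lambda_Y$, a
contradiction.

So, as in case (I), Proposition \ref{prop-move} applies to $g$ and to the
linear form $t$ on $\CC^n\times\CC^d$. Write
$j_mf(\gamma_p)=\sum_ka_k(p)z^k$, which is nonzero, and set
\begin{equation}
\eta_p(z)\coloneqq\lambda\sum_{k=0}^m\overline{a_{m-k}(p)}\,z^k.
\end{equation}
Here $\lambda>0$ is so small that $|(\gamma_p(0),\eta_p(0))|<r$ for all $p$.
The coefficient of $z^m$ in $j_mg(\gamma_p,\eta_p)$ is
$\lambda\sum_k|a_k(p)|^2$, which has a positive minimum on $P$. Apply
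Proposition \ref{prop-move} to the jets $(\gamma_p,\eta_p)$, with $\e$ less
than this minimum. By (d), the resulting jets $(\gamma',\eta')$ satisfy
$\eta'\cdot j_mf(\gamma')\neq0$ modulo $z^{m+1}$. Hence $\gamma'\in O$.
Properties (a), (b) and (c) pass to the first component $\gamma'$.
\end{proof}

\begin{proposition}\label{prop-open}
We have $\msupp(R\pi_!\kk_O)\subset\Lambda$.
\end{proposition}

\begin{proof}
Since $O$ is a complex manifold, the Verdier dual of $R\pi_!\kk_O$ is a shift
of $F\coloneqq R(\pi|_O)_\ast\kk_O$. It thus suffices to show that a point
$(x_0;\xi_0)\notin\Lambda$ does not lie in $\msupp(F)$. We use the notation
of Proposition \ref{prop-moveO}. Let $|y|<r$, and let $\varphi$ be a real
$C^1$ function with $\varphi(y)=0$ and
$|d\varphi(y)-\operatorname{Re}t|<1/(2C)$. We shall verify \eqref{eq-ss}.
For an open set $\Omega$, put $\Omega^-\coloneqq\Omega\cap\{\varphi<0\}$.
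Then
\begin{equation}\label{eq-stalk}
H^j(R\Gamma_{\{\varphi\geq0\}}F)_y\simeq
\varinjlim_{\Omega\ni y}H^j(O_\Omega,O_{\Omega^-}).
\end{equation}

Let $\Omega\subset\{|x|<r\}$ be a ball centered at $y$, of radius $r'$ so
small that $|d\varphi-\operatorname{Re}t|<1/(2C)$ on $\Omega$. Then
$d\varphi(w)>1/2$ on $\Omega$ for all $w\in K$. Choose $0<\tau'\leq\tau$ with
$C\tau'<r'/2$. Let $\Omega_1$ be a ball centered at $y$, of radius $<r'/2$,
on which $\varphi<\tau'/2$. For $x\in\Omega_1$, $w\in K$ and $\sigma\in I$ we
have
\begin{equation}\label{eq-decrease}
x-\sigma\tau'w\in\Omega,\qquad
\varphi(x-\sigma\tau'w)\leq\varphi(x)-\sigma\tau'/2.
\end{equation}

Let $\gamma\colon(P,Q)\to(O_{\Omega_1},O_{\Omega_1^-})$ be a continuous map
from a compact polyhedral pair. By \eqref{eq-decrease}, the points
$\gamma_p(0)-\sigma\tau'w$ with $(p,\sigma)\in P\times I$ and $w\in K$ form a
compact subset of $\Omega$. Those with
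$(p,\sigma)\in(Q\times I)\cup(P\times\{1\})$ form a compact subset of
$\Omega^-$. Apply Proposition \ref{prop-moveO} over $P\times I$ to the jets
$\gamma_p$ and the constant polynomials
$b_{(p,\sigma)}\coloneqq-\sigma\tau'$. For small $\e$, properties (b) and (c)
show that $\gamma'$ satisfies the hypotheses of Lemma \ref{lem-homotopy} with
$(M,M')=(O_\Omega,O_{\Omega^-})$. Hence every class in
$H^j(O_\Omega,O_{\Omega^-})$ pulls back to zero on $(P,Q)$.

As $\gamma$ was arbitrary, the restriction map
\begin{equation}
H^j(O_\Omega,O_{\Omega^-})\longrightarrow H^j(O_{\Omega_1},O_{\Omega_1^-})
\end{equation}
is zero. The limit \eqref{eq-stalk} therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Write $W=W_1\setminus W_2$ with Zariski open subsets $W_2\subset W_1$ of
$A_m$. The distinguished triangle
\begin{equation}\label{eq-tri1}
\SC_{W_2}(f)\longrightarrow\SC_{W_1}(f)\longrightarrow\SC_W(f)
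\overset{+1}{\longrightarrow}
\end{equation}
and case (I) of Proposition \ref{prop-open} give the second inclusion. In
case (II) we use the triangle
\begin{equation}\label{eq-tri2}
R\pi_!\kk_O\longrightarrow\kk_X[-2nm]\longrightarrow\SJ_m(Y)
\overset{+1}{\longrightarrow}.
\end{equation}
It gives $\msupp(\SJ_m(Y))\subset\Lambda_Y\cup T_X^\ast X$. The sheaf
$\SJ_m(Y)$ is supported on $Y$, and $\Lambda_Y$ contains the zero section
over $Y$. The first inclusion follows.
\end{proof}

Now let $H\subset X$ be a submanifold of codimension $c$. Then $O\cap J_mH$
is a closed submanifold of $O_H$ of codimension $mc$, and we have a Gysin
morphism on $H$:
\begin{equation}\label{eq-gysin}
R\pi_!\kk_{O\cap J_mH}[-2mc]\longrightarrow(R\pi_!\kk_O)|_H.
\end{equation}

\begin{proposition}\label{prop-gysin}
If $x_0\in H$ and $(T_H^\ast X)_{x_0}\cap\Lambda=\{0\}$, then
\eqref{eq-gysin} is an isomorphism near $x_0$.
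\end{proposition}

\begin{proof}
Assume first that $c=1$. Choose coordinates in which $H=\{t=0\}$ with $t$
linear, and take $r$ as in Proposition \ref{prop-moveO}. Let $O'\subset O$ be
the closed submanifold of jets $\gamma$ for which $t\circ\gamma$ is constant.
We claim that
\begin{equation}\label{eq-rel}
H^\ast(O_\Omega,O'_\Omega)=0
\quad\text{for every open set }\Omega\subset\{|x|<r\}.
\end{equation}
Let $\gamma\colon(P,Q)\to(O_\Omega,O'_\Omega)$ be a continuous map from a
compact polyhedral pair. Apply Proposition \ref{prop-moveO} over $P\times I$
with
\begin{equation}
b_{(p,\sigma)}\coloneqq-\sigma\bigl(t\circ\gamma_p-t(\gamma_p(0))\bigr).
\end{equation}
These polynomials vanish at $0$. By (b), the map $\gamma'$ takes values in
$O_\Omega$ if $\e$ is small. By (c), it equals $\gamma$ over
$(P\times\{0\})\cup(Q\times I)$. By (a), it takes values in $O'$ over
$P\times\{1\}$. Lemma \ref{lem-homotopy} now gives \eqref{eq-rel}.

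Hence $R(\pi|_O)_\ast\kk_O\to R(\pi|_{O'})_\ast\kk_{O'}$ is an isomorphism
near $x_0$. Its Verdier dual is, up to a shift, the Gysin morphism
$R\pi_!\kk_{O'}[-2m]\to R\pi_!\kk_O$. Both $O$ and $O'$ are submersive over
$X$, and $O'_H=O\cap J_mH$. So the restriction of this morphism to $H$ is
\eqref{eq-gysin}.

For $c>1$, choose a smooth hypersurface $H'\supset H$. The case $c=1$ applies
to $H'$. By induction, it remains to check the hypothesis for $H\subset H'$
and $f|_{H'}$. If it fails, there are points $x_j\to x_0$ of $H'$ and vectors
$\eta_j$ such that $\eta_j\cdot df(x_j)|_{H'}$ tends to a nonzero covector
conormal to $H$. In case (II) we have in addition $|\eta_j||f(x_j)|\to0$. The
norms of the covectors $\eta_j\cdot df(x_j)$ are bounded away from zero.
Dividing by these norms and passing to a subsequence, we obtain a nonzero
element of $(T_H^\ast X)_{x_0}\cap\Lambda$. This is a contradiction.
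\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-restr}]
The morphisms \eqref{eq-gysin} are compatible with inclusions of open sets
$O$, and for $O=J_mX$ they are isomorphisms. Hence the assertions follow from
Proposition \ref{prop-gysin} and the triangles \eqref{eq-tri1} and
\eqref{eq-tri2}.
\end{proof}

We record a first consequence for families of isolated singularities.

\begin{corollary}\label{cor-family}
Let $X$ be a neighborhood of $0$ in $\CC^{n-1}\times\CC_t$ and
$\Delta\coloneqq X\cap(\{0\}\times\CC)$. Assume that $\Delta\subset Y$, that
$Y\setminus\Delta$ is smooth of pure dimension, and that
$(0;dt)\notin\Lambda_Y$. Set $Y_\tau\coloneqq Y\cap\{t=\tau\}$. Then for
every $m$ the groups
\begin{equation}
H_c^\ast\bigl(J_mY_\tau\cap\pi^{-1}(0,\tau);\kk\bigr)
\end{equation}
are independent of $\tau$ for small $\tau$.
\end{corollary}

\begin{proof}
Shrinking $X$, we may assume that $\Lambda_Y$ contains no nonzero multiple of
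$dt$. Over $Y\setminus\Delta$ the jet scheme is an affine bundle, so there is
a distinguished triangle
\begin{equation}
\kk_{Y\setminus\Delta}[-2m\dim Y]\longrightarrow\SJ_m(Y)\longrightarrow
\SJ_m(Y)_\Delta\overset{+1}{\longrightarrow}.
\end{equation}
By Theorem \ref{thm-main}, the micro-supports of $\SJ_m(Y)$ and of
$\kk_Y=\SJ_0(Y)$ contain no nonzero multiple of $dt$. The same is clear for
$\kk_\Delta$. It therefore holds for $\kk_{Y\setminus\Delta}$ and for
$\SJ_m(Y)_\Delta$. By \cite[Proposition 5.4.4]{KS90}, the micro-support of
$\SJ_m(Y)|_\Delta$ lies in the zero section of $T^\ast\Delta$. So its
cohomology sheaves are locally constant. By Theorem \ref{thm-restr}, their
stalks are the groups in question, up to a shift by $2m$.
\end{proof}

\section{Euler obstructions and zeta functions}\label{sec-zeta}

In this section $X$ and $Y$ are algebraic and $\kk=\QQ$.

\begin{proof}[Proof of Theorem \ref{thm-zeta}]
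(i) By Theorem \ref{thm-main} and Lemma \ref{lem-adapt}, the restriction of
$\SJ_m(Y)$ to a stratum has locally constant cohomology sheaves. It underlies
a complex of mixed Hodge modules. Hence $E(J_mY\cap\pi^{-1}(x))$ is constant
on the stratum for every $m$. By \eqref{eq-cont}, so is $\ZHod_{Y,x}$, and
therefore also $\Ztop_{Y,x}$.

(ii) After a Tate twist by $-mc$ on its source, \eqref{eq-gysin} is a
morphism of complexes of mixed Hodge modules. Let $V\subset H$ be a locally
closed subvariety along which it is an isomorphism, in case (II). Taking
compactly supported cohomology over $V$ and passing to complements, we obtain
\begin{equation}\label{eq-E}
E(J_mY\cap\pi^{-1}(V))=(uv)^{mc}E(J_m(Y\cap H)\cap\pi^{-1}(V)).
\end{equation}
By Proposition \ref{prop-gysin} we may take $V=\{x\}$. The assertion then
follows from \eqref{eq-cont}.

(iii) The function $x\mapsto\Ztop_{Y,x}-1$ is constructible and supported on
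$Y$. Write it as $\sum_Sc_S\Eu_S$ with $c_S\in\QQ(s)$ and $S\subset Y$.
Suppose that $c_S\neq0$ for some $S$ whose conormal variety is not contained
in $\Lambda_Y$. Choose a general point $(x;\xi)$ of this conormal variety. It
lies outside $\Lambda_Y$, and in particular $\xi\neq0$. Choose a regular
function $\ell$ near $x$ as in Theorem \ref{thm-index}, with $d\ell(x)=\xi$.
As $\phi_{\ell,x}$ kills constant functions, we have
\begin{equation}\label{eq-cs}
\phi_{\ell,x}(\Ztop_Y)=\pm c_S.
\end{equation}

For an $X$-variety $g\colon V\to X$, set
\begin{equation}
\Phi(V)\coloneqq\sum_{j,k}(-1)^j
\dim\mathrm{Gr}^W_kH^j(\phi_\ell Rg_!\QQ_V)_x\cdot q^{k/2}.
\end{equation}
This is additive in $V$ and satisfies $\Phi(\LL\cdot V)=q\,\Phi(V)$. Its
value at $q=1$ is $\phi_{\ell,x}$ applied to the function
$y\mapsto\chi(g^{-1}(y))$. We have $\Phi(X)=0$, and Theorem \ref{thm-main}
gives $\Phi(J_mY)=0$ for all $m$. By \eqref{eq-cont} and \eqref{eq-DL}, we
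obtain the identity of rational functions
\begin{equation}
\sum_I\Phi(E_I^\circ)\prod_{i\in I}
\frac{(q-1)q^{-\nu_i}T^{N_i}}{1-q^{-\nu_i}T^{N_i}}=0.
\end{equation}
Substitute $T=q^{-s}$ for a positive integer $s$ and let $q\to1$. The left
hand side tends to $\phi_{\ell,x}(\Ztop_Y)(s)$. By \eqref{eq-cs}, the
rational function $c_S$ vanishes at all positive integers. This is a
contradiction.
\end{proof}

\begin{corollary}\label{cor-poles}
Let $x_\alpha$ be a general point of $S_\alpha$. For every $x\in Y$, the
function $\Ztop_{Y,x}-1$ is an integral linear combination of the functions
$\Ztop_{Y,x_\alpha}-1$ with $x\in S_\alpha$. In particular, every pole of
$\Ztop_{Y,x}$ is a pole of one of these.
\end{corollary}

\begin{proof}
By Theorem \ref{thm-zeta}(iii) we have
\begin{equation}
\Ztop_{Y,x_\alpha}-1=c_\alpha+\sum_{S_\beta\supsetneq S_\alpha}
c_\beta\,\Eu_{S_\beta}(x_\alpha).
\end{equation}
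Solve this unitriangular system for the $c_\alpha$ with $x\in S_\alpha$, and
substitute the result into the formula at $x$.
\end{proof}

\begin{corollary}\label{cor-proper}
Let $t\colon X\to\Delta$ be a smooth morphism to a smooth connected curve
which is proper on $Y$. Assume that $dt(x)\notin\Lambda_Y$ for all $x\in Y$.
Then for every $m$ the Hodge--Deligne polynomial of the jet scheme
$J_m(Y\cap t^{-1}(\tau))$ is independent of $\tau\in\Delta$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm-main} and \cite[Proposition 5.4.4]{KS90}, the cohomology
sheaves of $Rt_!\SJ_m(Y)$ are locally constant. Hence
$E(J_mY\cap\pi^{-1}t^{-1}(\tau))$ is independent of $\tau$. Now apply
\eqref{eq-E} with $H=t^{-1}(\tau)$ and $V=Y\cap H$.
\end{proof}

\section{The case of complex hypersurfaces}\label{sec-hyp}

Let $d=1$ and $Y=\{f=0\}$. By the {\L}ojasiewicz gradient inequality, the
quotient $|f|/|df|$ tends to $0$ as we approach $Y$ from outside. So the
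second condition in \eqref{eq-lambda} follows from the first, and Theorem
\ref{thm-hyp} gives
\begin{equation}\label{eq-hyp}
\Lambda_Y=T_f^\ast X|_Y=\msupp(\CC_Y).
\end{equation}
The projectivization of $T_f^\ast X$ is the blow-up of the Jacobian ideal.
Hence the $S_\alpha$ are the components of $Y$ and the images in $Y$ of the
components of the exceptional divisor of this blow-up.

\begin{proof}[Proof of Corollary \ref{cor-whitney}]
For $m\geq1$ and $W=\{z^m\}$, the sheaf $\SC_W(f)$ is supported on $Y$. By
Theorem \ref{thm-main} and \eqref{eq-hyp}, its micro-support and that of
$\SJ_m(Y)$ lie in $\msupp(\CC_Y)$. The assertions now follow from Theorem
\ref{thm-hyp}, Lemma \ref{lem-adapt} and Theorem \ref{thm-zeta}(i).
\end{proof}

A submanifold transversal to a Whitney stratum satisfies the hypotheses of
Theorems \ref{thm-restr} and \ref{thm-zeta}(ii). Thus the members of a
Whitney equisingular algebraic family of hypersurface germs have the same
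Hodge and topological zeta functions, whatever the dimension of their
singular loci.

Next we recover the theorem of Fern\'andez de Bobadilla and Pe{\l}ka for
holomorphic families.

\begin{corollary}[\cite{FP24}]\label{cor-mu}
Let $f(x,t)=f_t(x)$ be a holomorphic family of germs at $0\in\CC^{n-1}$ with
$f_t(0)=0$, having isolated critical points with constant Milnor number. Then
the multiplicity of $f_t$ is constant.
\end{corollary}

\begin{proof}
By conservation of the Milnor number, $\partial_xf$ vanishes only on the
$t$-axis near the origin. By the theorem of L\^e and Saito \cite{LS73}, we
have $|\partial_tf|\leq C|\partial_xf|$ there. Hence
$(0;dt)\notin T_f^\ast X$, and Corollary \ref{cor-family} applies. The space
of $m$-jets of $\{f_\tau=0\}$ centered at $0$ is a closed algebraic subset of
$\CC^{(n-1)m}$. It is the whole space if and only if the multiplicity of
$f_\tau$ exceeds $m$. This is detected by its compactly supported cohomology
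in degree $2(n-1)m$.
\end{proof}

Corollary \ref{cor-poles} also forces cancellations of candidate poles which
are not evident on a resolution.

\begin{corollary}\label{cor-hesse}
Let $f$ be a homogeneous polynomial of degree $\geq2$ whose Hessian
determinant vanishes identically. Then every pole of $\Ztop_{Y,0}$ is a pole
of $\Ztop_{Y,x}$ for some $x\neq0$.
\end{corollary}

\begin{proof}
By homogeneity, the fiber of $T_f^\ast X$ over $0$ is the closure of the
image of the gradient map. By assumption it is not the whole of
$T_0^\ast X$. So $\{0\}$ is not among the $S_\alpha$.
\end{proof}

\begin{example}
The Hessian of $f=x_0y_0^2+x_1y_0y_1+x_2y_1^2$ on $\CC^5$ vanishes. The
singular locus of $Y$ is $\Pi=\{y_0=y_1=0\}$, and it contains the cone
$Q=\{x_1^2=4x_0x_2\}$. Blowing up $\Pi$ gives a log resolution, whose
exceptional divisor has $(N,\nu)=(2,2)$. On $Y\setminus\Pi$, $\Pi\setminus Q$
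and $Q\setminus\{0\}$, the topological zeta function is respectively
\begin{equation}
\frac1{s+1},\qquad\frac1{(s+1)^2},\qquad\frac{s+2}{2(s+1)^2}.
\end{equation}
The fiber over the origin is a projective line contained in the strict
transform, so $\Ztop_{Y,0}=1/(s+1)^2$. This is an integral combination of the
three functions above, as Corollary \ref{cor-poles} predicts, although the
multiplicity jumps from $2$ to $3$ at the origin.
\end{example}

\section{The case of complete intersection varieties}\label{sec-ci}

Now let $Y=\{f_1=\cdots=f_d=0\}$ be a complete intersection. A Whitney
stratification $\mathcal{S}$ of $Y$ satisfies Thom's condition for $f$ if
every limit of tangent spaces to smooth fibers of $f$, at a point of a
stratum, contains the tangent space of that stratum. Equivalently,
$T_f^\ast X|_Y\subset\bigsqcup_{S\in\mathcal{S}}T_S^\ast X$. Theorem
\ref{thm-main}, Lemma \ref{lem-adapt} and Theorem \ref{thm-zeta} give the
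following.

\begin{corollary}
Assume that $\mathcal{S}$ satisfies Thom's condition for $f$. Then the
cohomology sheaves of all the $\SJ_m(Y)$ and $\SC_W(f)$ are locally constant
on the strata of $\mathcal{S}$. In the algebraic situation, the Hodge and
topological zeta functions of $Y$ are locally constant on them.
\end{corollary}

Such a stratification need not exist. In \cite{FT26} it is shown that the map
$(xu,xv+yz)$ on $\CC^5$ violates Thom's condition in every direction. The
statements of Theorems \ref{thm-main}--\ref{thm-zeta} involving $\Lambda_Y$
apply to it nevertheless.

For a family $f(x,t)$, Lemma \ref{lem-lambda} shows that
$(0;dt)\notin\Lambda_Y$ if and only if
\begin{equation}\label{eq-intcl}
|\eta\cdot\partial_tf|\leq C\bigl(|\eta\cdot\partial_xf|+|\eta||f|\bigr)
\qquad(\eta\in\CC^d)
\end{equation}
holds near the origin for some $C>0$. So Corollary \ref{cor-family} applies
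to every family satisfying \eqref{eq-intcl} whose total space contains the
$t$-axis and is smooth outside it. The last example shows that
\eqref{eq-intcl} cannot be replaced by Whitney equisingularity.

\begin{example}\label{ex-ci}
Let $Y\subset\CC^4$ be defined by
\begin{equation}
f_1=x_2^2-x_1^3-tx_3,\qquad f_2=x_3^2-x_1^5x_2.
\end{equation}
This is the classical deformation of the monomial curve with semigroup
$\langle4,6,13\rangle$ into a plane branch. Near the origin, $Y$ is
parametrized bijectively by
\begin{equation}
(u,t)\longmapsto(u^4,\ u^6\theta^2,\ u^{13}\theta,\ t),
\end{equation}
where $\theta=\theta(tu)$ solves $\theta^4-1=tu\theta$ with $\theta(0)=1$.
The tangent plane at such a point contains a vector $\partial_t+O(|u|^7)$,
while the distance to the $t$-axis is comparable to $|u|^4$. So Verdier's
condition (w) holds, and the $t$-axis is a Whitney stratum.

However, the Zariski tangent space of $Y$ at $(0,t)$ has dimension $3$ for
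$t\neq0$ and dimension $4$ for $t=0$. Hence $\SJ_1(Y)$ is not locally
constant along the axis. The Verdier specialization detects this. At the
points $(0,0,x_3,0)$, the vectors $\eta=(-1/x_3,0)$ satisfy
$\eta\cdot df=dt$ and $|\eta||f|=|x_3|$. Therefore $(0;dt)\in\Lambda_Y$.
\end{example}

\appendix
\section{A construction of the fixed point transfer}\label{ap-A}

We prove Lemma \ref{lem-dold}. Let $L\subset\RR^N$ and
$G\colon P\times L\to L$ define $q\colon\Sigma\to P$. Let
$\varrho\colon\RR^N\to L$ be the nearest point retraction, and set
\begin{equation}
h\colon P\times\RR^N\longrightarrow\RR^N,\qquad
h(p,v)\coloneqq v-G(p,\varrho(v)).
\end{equation}
Then $h^{-1}(0)=\Sigma$. The orientation class of $\RR^N$ is a morphism
$\kk_{\{0\}}\to\kk_{\RR^N}[N]$. Its inverse image by $h$ is a morphism
$\kk_\Sigma\to\kk_{P\times\RR^N}[N]$. Taking the direct image with proper
supports to $P$, we obtain
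\begin{equation}
\mathrm{tr}\colon Rq_\ast\kk_\Sigma\longrightarrow\kk_P.
\end{equation}
The composite of the adjunction $\kk_P\to Rq_\ast\kk_\Sigma$ with
$\mathrm{tr}$ is an endomorphism of the sheaf $\kk_P$. By proper base change,
on the stalk at $p$ it is multiplication by the degree of the proper map
$h(p,\cdot)$. This map is at bounded distance from the identity, so its
degree is $1$. Hence the adjunction morphism has a left inverse. Tensoring
with $\kk_{P\setminus Q}$ and taking cohomology, we find that
$H^\ast(P,Q)\to H^\ast(\Sigma,q^{-1}Q)$ has a left inverse as well. \qed

\end{document}
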